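\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{problem}{Problem}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{On the $L^2$ problem for time-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Deift--Killip theorem to potentials that are periodic in time. A square integrable potential does not change the absolutely continuous spectrum of the one-dimensional Floquet operator, including its infinite multiplicity. No smoothness or smallness is assumed, and the exponent $2$ is sharp.
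\end{abstract}
\maketitle

The subject of this paper is the Schr\"odinger equation
\begin{equation}\label{eq}
i\partial_t\psi=-\partial_x^2\psi+V(t,x)\psi,\qquad x\in\R,
\end{equation}
with a real potential that is periodic in time. By scaling, we take the period to be $2\pi$ and write $\T=\R/2\pi\Z$. Let $U(t,s)$ be the propagator. The long-time behavior of solutions is governed by the monodromy operator $U(2\pi,0)$ or, equivalently, by the Floquet Hamiltonian
\[
K=K_0+V,\qquad K_0=-i\partial_t-\partial_x^2,
\]
on $L^2(\T\times\R)$. The spectrum of $K_0$ is absolutely continuous (a.c.) and has infinite multiplicity on the whole line.

For potentials independent of $t$, Deift and Killip \cite{DK} proved the $L^2$ conjecture: the a.c.\ spectrum is preserved whenever $V\in L^2$. The corresponding question for \eqref{eq} is the following.

\begin{problem}
Suppose that
\[
\int_0^{2\pi}\!\!\int_\R V^2(t,x)\,dx\,dt<\infty .
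\]
Is the a.c.\ part of $K$ unitarily equivalent to $K_0$?
\end{problem}

We prove that it is (Theorem \ref{main}), by means of a matrix Szeg\H{o} estimate which depends on $V$ only through its $L^2$ norm (Theorem \ref{szego}). In particular, the result applies to all measurable potentials with
\begin{equation}\label{power}
|V(t,x)|\le C(1+|x|)^{-\alpha},\qquad \alpha>1/2 .
\end{equation}
It fails for $\alpha=1/2$, and hence in $L^p$ for every $p>2$, already for static potentials \cite{KU}. In the first section, we bound the spectral density from below by a quotient of two determinants and estimate the numerator. In the second one, we dispose of the denominator and prove the theorems. Two auxiliary lemmas are placed in the appendix.

Scattering theory for time-periodic potentials goes back to Yajima \cite{Y1} and Howland \cite{H}, who treated the short-range case, $\alpha>1$. The long-range theory of Kitada and Yajima \cite{KY} and the Mourre theory of \cite{Yo,MS,AK} give much more than the location of the a.c.\ spectrum, but they require decay of the derivatives of the long-range part. We know of no earlier result for $1/2<\alpha\le1$ without such conditions, even for $V=q(x)\cos t$. The theorem of Deift and Killip, in turn, has been extended to finite matrix potentials \cite{MV}, and to operator-valued potentials for almost every value of a coupling constant \cite{D1}. The operator $K$ has infinitely many open channels at every energy, with unbounded velocities, and $V(K_0-i)^{-1}$ is Hilbert--Schmidt only if $V=0$. Infinitely many open channels are also the main obstacle in the multidimensional $L^2$ problem, see \cite{D3}.

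Several ingredients of the proof are borrowed. Deriving an entropy bound from a crude estimate of a regularized determinant, after a unimodular WKB factor has been removed, is the method of Killip \cite{K} and Denisov \cite{D2}. The semicontinuity argument is due to Killip and Simon \cite{KS}. Our numerator is built from two Green's functions of Faddeev's type, which are familiar from inverse scattering for \eqref{eq}, see \cite{M,Z}. What is added here is a way to glue them so that the determinant detects the spectral density, and the use of periodicity in the quasi-energy to remove the denominator.

We fix some notation. The circle $\T$ carries the measure $dt/2\pi$, and $\|V\|$ is the norm in $L^2(\T\times\R)$. We put $\br n=1+|n|$, and $\chi_\pm$ is the indicator of $\{\pm x>0\}$. Positive constants $C,c$ may change from line to line. The Schatten classes are denoted by $S_p$, and the weak ones by $S_{p,\infty}$. For $Q\in S_1$,
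\[
\det{}_2(I+Q)=\det(I+Q)e^{-\tr Q},\qquad
\det{}_3(I+Q)=\det{}_2(I+Q)e^{\frac12\tr Q^2}.
\]
The function $\det_3$ extends continuously to $S_3$, vanishes only if $I+Q$ has a kernel, and satisfies (see \cite[Chapter 9]{S})
\begin{equation}\label{det3}
\ln|\det{}_3(I+Q)|\le C\|Q\|_{S_3}^3;\qquad
\ln|\det{}_3(I+Q)|\ge -C\ \text{ if }\ \|Q\|_{S_3}\le \tfrac12 .
\end{equation}

For unbounded $V\in L^2(\T\times\R)$, the operator $K$ is defined in the usual way (cf.\ \cite{H,Y2}). By the Strichartz estimate $\|\int e^{-is\partial_x^2}F(s)ds\|_2\le C\|F\|_{L^{4/3}_tL^1_x}$, the Duhamel operator of \eqref{eq} has norm at most $C|J|^{1/4}\|V\|$ on $C(J;L^2(\R))$ for short intervals $J$. Hence $U(t,s)$ exists and depends continuously on $V\in L^2$ in the operator norm, locally uniformly in $t,s$. It is unitary, by approximation. Then $K$ is the generator of the group
\[
(e^{-isK}u)(t)=U(t,t-s)u(t-s).
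\]
In particular, convergence of potentials in $L^2$ implies weak convergence of the spectral measures of $K$.

\section{Two determinants and the spectral density.}

Write $u=\sum_n u_n(x)e^{-int}$ and call $u_n$ the component of $u$ in the $n$-th channel. Then
\[
(Ku)_n=-u_n''-nu_n+\sum_mV_{n-m}u_m,\qquad
V_{-n}=\overline{V_n},\qquad \|V\|^2=\sum_n\|V_n\|_2^2 .
\]
We call $V$ \emph{regular} if it is a real trigonometric polynomial in $t$ with coefficients in $C_c^\infty(\R)$. In this section $V$ is regular.

Fix integers $M\ge r\ge1$, numbers $0<E_1<E_2$ and $Y\ge1$, and
\begin{equation}\label{delta}
0<\delta\le (E_2+2Y+r+1)^{-1/2}.
\end{equation}
Put
\[
\Sigma=\{z=E+iy:\ E_1\le E\le E_2+1,\ 0\le y\le 2Y\}.
\]
For real $s$ and $\Im z\ge0$, let
\[
k_s=\sqrt{z+s},\qquad \beta_s=\Im k_s ,
\]
with the root taken in the closed first quadrant. By \eqref{delta}, we have $\delta|k_s|\le1$ for $z\in\Sigma$ and $|s|\le r$.

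Let $\Pi_M$ be the projection onto the channels $|n|\le M$, and $K_M=K_0+\Pi_MV\Pi_M$. Let $f$ be either of the two functions
\begin{equation}\label{f}
f^+(x)=\chi_{[-\delta,\delta]}(x),\qquad f^-(x)=\sgn x\cdot\chi_{[-\delta,\delta]}(x).
\end{equation}
The vectors $f(x)e^{-int}$, $0\le n<r$, generate an $r\times r$ matrix spectral measure of $K$. We denote the density of its a.c.\ part by $\rho(E)$, and the same object for $K_M$ by $\rho_M(E)$.

Set $\hat f(k)=\int f(x)e^{ikx}dx$ and, for $0\le n<r$,
\[
\theta_n(x')=\frac{e^{ik_nx'}}{\hat f(k_n)}\int f(x)e^{ik_n|x-x'|}dx,\qquad
\sigma_n=\theta_n-\chi_- .
\]

\begin{lemma}\label{theta}
For $z\in\Sigma$ and $0\le n<r$, we have $|\hat f^+(k_n)|\ge\delta$ and $|\hat f^-(k_n)|\ge\delta^2|k_n|/2$. Moreover, $\sigma_n(x')=0$ for $x'<-\delta$, and
\[
|\sigma_n(x')|\le Ce^{-2\beta_n|x'|},\qquad x'\in\R,
\]
with an absolute constant $C$.
\end{lemma}
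\begin{proof}
The first claim follows from $\delta|k_n|\le1$ and the formulas
\[
\hat f^+(k)=2k^{-1}\sin k\delta,\qquad \hat f^-(k)=2ik^{-1}(1-\cos k\delta).
\]
We have $\theta_n=1$ for $x'<-\delta$, and $\theta_n=\pm e^{2ik_nx'}$ for $x'>\delta$. For $|x'|\le\delta$, the integral in the definition of $\theta_n$ is at most $2\delta$ in modulus if $f=f^+$. If $f=f^-$, we may subtract $1$ from the exponential, which gives the bound $4\delta^2|k_n|$. In both cases $|\theta_n|\le C$ there.
\end{proof}

Put also $\theta_n=0$ for $n<0$ and $\theta_n=1$ for $n\ge r$. Consider the operators $R$ and $G$ which act in the $n$-th channel by the kernels
\[
R_n(x,x')=\frac{i}{2k_n}e^{ik_n|x-x'|},\qquad
G_n(x,x')=R_n(x,x')-\frac{i}{2k_n}\theta_n(x')e^{ik_n(x-x')}.
\]
Thus $R$ is the free resolvent. Choose $L\ge\delta$ so that $V=0$ for $|x|\ge L$. Unless stated otherwise, we regard $R$, $G$ and the Hermitian matrix $V=(V_{n-m})_{|n|,|m|\le M}$ as operators on $L^2([-L,L];\C^{2M+1})$. There $R$ and $G$ belong to $S_1$, since they map $L^2$ boundedly into the Sobolev space $H^2$. Define
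\[
\Delta_M(z)=\det{}_2(I+RV),\qquad D_M(z)=e^{-\xi(z)}\det{}_2(I+GV),
\]
where
\[
\xi(z)=\sum_{n=0}^{r-1}\frac{i}{2k_n}\int\sigma_nV_0\,dx .
\]
The function $\Delta_M$ is holomorphic near every point of $\overline{\C^+}\setminus\Z$, and $D_M$ near every point of $\Sigma\setminus\Z$. Also, $\Delta_M\ne0$ in $\C^+$, because a nonzero solution of $u=-RVu$ would extend to an eigenfunction of $K_M$ with eigenvalue $z$. So the real zeros of $\Delta_M$ form a set of measure zero.

\begin{lemma}\label{density}
For almost every $E\in[E_1,E_2+1]$,
\[
\det\rho_M(E)\ge c\,\frac{|D_M(E)|^2}{|\Delta_M(E)|^2},
\]
where $c>0$ depends only on $r,E_1,E_2,\delta$.
\end{lemma}
\begin{proof}
Take $z=E\notin\Z$ with $\Delta_M(E)\neq0$. Then $k_n>0$ in the open channels $n>-E$, and $k_n$ is imaginary in the others. For $0\le m\le M$, let $e_m$ be equal to $e^{ik_mx}$ in the $m$-th channel and to zero elsewhere. Put $\psi_m=(I+RV)^{-1}e_m$. The formula $\psi_m=e_m-RV\psi_m$ extends $\psi_m$ to a solution of $K_M\psi=E\psi$ on $\R$, and
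\[
(\psi_m)_n=
\begin{cases}
\delta_{nm}e^{ik_nx}+b_{nm}e^{-ik_nx},& x<-L,\\
a_{nm}e^{ik_nx},& x>L .
\end{cases}
\]
For $\psi=\sum_m c_m\psi_m$, the current $\Im\sum_n\psi_n'\overline{\psi_n}$ does not depend on $x$. Hence
\[
\sum_{n>-E}k_n\bigl(|(ac)_n|^2+|(bc)_n|^2\bigr)=\sum_mk_m|c_m|^2 ,
\]
and the matrix
\[
T=\bigl(k_n^{1/2}a_{nm}k_m^{-1/2}\bigr),\qquad r\le n\le M,\quad 0\le m\le M,
\]
is a contraction. Introduce also
\[
B=\Bigl(k_m^{-1/2}\int f\,(\psi_m)_n\,dx\Bigr),\qquad 0\le n<r,\quad 0\le m\le M .
\]

The resolvent of $K_M$, compressed to our space, has the boundary value $(I+RV)^{-1}R$. Its imaginary part is
\[
(I+RV)^{-1}(\Im R)\bigl((I+RV)^{-1}\bigr)^* .
\]
The kernel of $\Im R$ is $(2k_n)^{-1}\cos k_n(x-x')$ in the open channels and zero in the others. Therefore $\Im R\ge\sum_{m=0}^M(4k_m)^{-1}(\cdot,e_m)e_m$, and for a.e.\ $E$
\begin{equation}\label{BB}
\rho_M(E)\ge(4\pi)^{-1}BB^* .
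\end{equation}

Next, $(R-G)h=\sum_{n=0}^M\ell_n(h)e_n$, where
\[
\ell_n(h)=\frac{i}{2k_n}\int\theta_n(x')e^{-ik_nx'}h_n(x')\,dx' .
\]
It follows that
\[
F:=\frac{\det(I+GV)}{\det(I+RV)}=\det\bigl(\delta_{nm}-\ell_n(V\psi_m)\bigr)_{0\le n,m\le M}.
\]
For $n\ge r$, the entry of this matrix equals $a_{nm}$. For $n<r$, the definition of $\theta_n$ gives $\ell_n(h)=\hat f(k_n)^{-1}\int f\,(Rh)_n\,dx$, so the entry equals $\hat f(k_n)^{-1}\int f\,(\psi_m)_n\,dx$. Conjugate the matrix by $\operatorname{diag}(k_n^{1/2})$ and apply the Hadamard--Fischer inequality to its two blocks of rows. By \eqref{BB} and Lemma \ref{theta},
\[
|F|^2\le\prod_{n=0}^{r-1}\frac{k_n}{|\hat f(k_n)|^2}\cdot\det BB^*\cdot\det TT^*\le C\det\rho_M(E).
\]
Finally,
\[
\tr (R-G)V=\sum_{n=0}^M\ell_n(Ve_n)
=\xi+\sum_{n=0}^{r-1}\frac{i}{2k_n}\int_{-\infty}^0V_0\,dx+\sum_{n=r}^M\frac{i}{2k_n}\int_\R V_0\,dx .
\]
The last two sums are purely imaginary. Thus $|D_M/\Delta_M|=|F|$.
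\end{proof}

We turn to estimates of $D_M$ for $y>0$. \emph{In the rest of this section the constants depend only on $r,E_1,E_2$.} In particular, they do not depend on $V,M,L,Y,\delta$. The function $s\mapsto\beta_s$ is strictly decreasing. Put
\[
\tau_N=\beta_{N-1/2},\qquad \gamma_n=\min_{N\in\{0,r\}}|\beta_n-\tau_N|,
\]
and
\[
\varepsilon=\min(y,1),\qquad \eta(y)=\varepsilon^{-1}(1+y)^{-1/5}.
\]

\begin{lemma}\label{gaps}
For $z\in\Sigma$ with $y>0$,
\begin{align}
|k_n|^2&\ge c\varepsilon(y+\br n), && n\in\Z,\label{g1}\\
\gamma_n&\ge c\varepsilon(1+y)^{-1/2}\min(\br n,1+y), && n\in\Z,\label{g2}\\
\gamma_n&\ge c\varepsilon\br n(y+\br n)^{-1/2}, && n<r.\label{g3}
\end{align}
\end{lemma}
\begin{proof}
The first bound follows from $|k_n|^2\ge\max(y,|n|-E_2-1)$. Since $2\beta_s\Re k_s=y$, we have
\[
-\frac{d\beta_s}{ds}=\frac{\beta_s}{2|k_s|^2}\ge\frac{y}{4|k_s|^3}\ge c\varepsilon(1+y)^{-1/2}
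\]
for $|s-N+1/2|\le1+y$, $N\in\{0,r\}$. Integration and monotonicity give \eqref{g2}. For any fixed $C_1$, this implies \eqref{g3} in the range $\br n\le C_1(1+y)$. If $C_1$ is large, $n<r$ and $\br n>C_1(1+y)$, then $n$ is negative and $\beta_n\ge(|n|-E)^{1/2}\ge2\tau_0$. So $\gamma_n\ge\beta_n/2\ge c\br n^{1/2}$.
\end{proof}

For $N\in\{0,r\}$, let $G^N$ act in the $n$-th channel by convolution on $\R$ with
\[
G^N_n(s)=\frac{i}{2k_n}\bigl(e^{ik_n|s|}-\chi_{n\ge N}\,e^{ik_ns}\bigr).
\]
We have $\beta_n>\tau_N$ for $n<N$, and $\beta_n<\tau_N$ for $n\ge N$. In the latter case $G_n^N(s)=0$ for $s>0$. Consequently,
\begin{equation}\label{kernel}
|e^{\tau_Ns}G_n^N(s)|\le|k_n|^{-1}e^{-\gamma_n|s|}.
\end{equation}
This integrable function is a fundamental solution of $-(\partial_s-\tau_N)^2-k_n^2$. Hence $e^{\tau_Nx}G^Ne^{-\tau_Nx}$ is the Fourier multiplier on $\T\times\R$ with symbol
\[
g_N(n,p)=\frac1{(p+i\tau_N)^2-k_n^2},\qquad (n,p)\in\Z\times\R .
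\]
In contrast to the symbol of the free resolvent, it belongs to weak $L^2$.

\begin{lemma}\label{symbol}
For $z\in\Sigma$ with $y>0$, we have $\|g_N\|_{L^{2,\infty}(\Z\times\R)}\le C\eta(y)$.
\end{lemma}
\begin{proof}
The larger of the two numbers $|p+i\tau_N\pm k_n|$ is at least $|k_n|$, and
\[
|p+i\tau_N\pm k_n|\ge\max(\gamma_n,|p\pm\Re k_n|).
\]
So the set $\{p:|g_N(n,p)|>\lambda\}$ has measure at most $4/(\lambda|k_n|)$, and it is empty unless $\lambda|k_n|\gamma_n<1$. Thus
\[
\lambda^2\,\bigl|\{|g_N|>\lambda\}\bigr|\le4\sum_{n:\ \lambda|k_n|\gamma_n<1}\frac{\lambda}{|k_n|}.
\]
By \eqref{g1} and \eqref{g2}, the terms with $\br n\le1+y$ contribute at most
\[
4\sum_{\br n\le1+y}\frac1{|k_n|^2\gamma_n}\le C\varepsilon^{-2}(1+y)^{-1/2}\ln(2+y).
\]
In the remaining terms, $|k_n|\ge c(\varepsilon\br n)^{1/2}$ and $\gamma_n\ge c\varepsilon(1+y)^{1/2}$. They occur only for $\br n^{1/2}\le C\lambda^{-1}\varepsilon^{-3/2}(1+y)^{-1/2}$, so their sum is at most $C\varepsilon^{-2}(1+y)^{-1/2}$. Both contributions are bounded by $C\eta^2(y)$.
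\end{proof}

We will use Cwikel's theorem in the general form given in \cite[Theorem 3.1]{F}. For the Fourier transform $\Phi:L^2(\T\times\R)\to L^2(\Z\times\R)$ and the exponent $4$, it states that
\begin{equation}\label{cwikel}
\|W\Phi^*g\|_{S_{4,\infty}}\le C\|W\|_{L^4(\T\times\R)}\|g\|_{L^{4,\infty}(\Z\times\R)} .
\end{equation}

\begin{lemma}\label{rough}
There is $C_0=C_0(r,E_1,E_2)$ with the following property. Let $z\in\Sigma$, $y>0$, and $\kappa=C_0\eta(y)\|V\|$. Then
\[
\ln|D_M(z)|\le C(1+\kappa)^3 .
\]
If $\kappa\le1/2$, then also $\ln|D_M(z)|\ge-C$.
\end{lemma}
\begin{proof}
Let $W=|V|^{1/2}$ and $\widetilde W=W\sgn V$, as functions on $\T\times\R$. Let
\[
\varphi(x)=\min(\tau_0x,\tau_rx),
\]
so that $\varphi=\tau_0x$ for $x<0$ and $\varphi=\tau_rx$ for $x>0$. On $L^2(\T\times\R)$, consider
\[
Q=\widetilde We^{\varphi}\,\Pi_MG\,e^{-\varphi}W .
\]
Since $W$ has compact support, cyclicity of the trace and the determinant gives $\det_2(I+GV)=\det_2(I+Q)$. Hence
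\[
D_M=\det{}_3(I+Q)\exp\bigl(-\tfrac12\tr Q^2-\xi\bigr).
\]
In view of \eqref{det3}, it suffices to show that
\begin{equation}\label{three}
\|Q\|_{S_3}+|\tr Q^2|^{1/2}+|\xi|\le C\eta\|V\| .
\end{equation}

By the definition of $\theta_n$,
\[
G=G^0\chi_-+G^r\chi_+-P,
\]
where $P$ acts only in the channels $0\le n<r$, with the rank one kernels
\[
P_n(x,x')=\frac{i}{2k_n}e^{ik_nx}\cdot e^{-ik_nx'}\sigma_n(x').
\]
Accordingly, write $Q=Q_1-Q_2$, where $Q_2$ comes from $P$.

\emph{The finite rank part.} For $0\le n<r$, we have $\tau_r<\beta_n<\tau_0$ and $\gamma_n\le\beta_n$. By Lemma \ref{theta} and $\tau_0\delta\le1$,
\[
|e^{\varphi(x)}e^{ik_nx}|\le e^{-\gamma_n|x|},\qquad
|e^{-\varphi(x')}e^{-ik_nx'}\sigma_n(x')|\le Ce^{-\gamma_n|x'|}.
\]
The Cauchy--Schwarz inequality gives $\|We^{-\gamma|x|}\|_2^2\le\|V\|\gamma^{-1/2}$, and also $|\int\sigma_nV_0\,dx|\le C\|V\|\gamma_n^{-1/2}$. Using \eqref{g1} and \eqref{g2}, we get
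\begin{equation}\label{Q2}
\|Q_2\|_{S_1}+|\xi|\le C\|V\|\sum_{n=0}^{r-1}|k_n|^{-1}\gamma_n^{-1/2}\le C\eta\|V\| .
\end{equation}

\emph{The norm of $Q_1$.} This operator is the sum of the two terms
\[
e^{\varphi-\tau_Nx}\,\widetilde W\,\Phi^*\chi_{|n|\le M}\,g_N\,\Phi\,W\chi_\mp,\qquad N=0,r,
\]
and $e^{\varphi-\tau_Nx}\le1$. Split $g_N$ into two factors of modulus $|g_N|^{1/2}$ and apply \eqref{cwikel} to each of them. Since $S_{4,\infty}\subset S_6$ and $\|W\|_{L^4}^2=\|V\|$, H\"older's inequality and Lemma \ref{symbol} yield
\begin{equation}\label{Q1}
\|Q_1\|_{S_3}\le C\eta\|V\| .
\end{equation}

\emph{The trace of $Q_1^2$.} Let $\Gamma_n(x,x')$ be the kernel of $e^\varphi(G^0\chi_-+G^r\chi_+)e^{-\varphi}$ in the $n$-th channel. By \eqref{kernel} and $\varphi\le\tau_Nx$,
\[
|\Gamma_n(x,x')|\le|k_n|^{-1}e^{-\gamma_n|x-x'|}.
\]
Moreover, $\Gamma_n(x,x')=0$ if $n\ge r$ and $x>x'$. The symmetry $(n,x)\leftrightarrow(m,x')$ gives
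\[
\tr Q_1^2=2\sum_{|n|,|m|\le M}\iint_{x>x'}\Gamma_n(x,x')V_{n-m}(x')\Gamma_m(x',x)V_{m-n}(x)\,dx\,dx',
\]
and only $n<r$ contributes. By Young's inequality, \eqref{g1} and \eqref{g3},
\[
|\tr Q_1^2|\le2\sum_{l}\|V_l\|_2^2\sum_{n<r}\frac1{|k_n||k_{n-l}|\gamma_n}
\le\frac{C}{\varepsilon^2}\sum_l\|V_l\|_2^2\sum_{n}\frac1{\br n(y+\br{n-l})^{1/2}}.
\]
H\"older's inequality with exponents $10/9$ and $10$ bounds the inner sum by $C(1+y)^{-2/5}$, uniformly in $l$. Thus $|\tr Q_1^2|\le C\eta^2\|V\|^2$. Since
\[
|\tr Q^2-\tr Q_1^2|\le\|Q_2\|_{S_1}\bigl(2\|Q_1\|_{S_3}+\|Q_2\|_{S_1}\bigr),
\]
the estimate \eqref{three} follows from \eqref{Q2} and \eqref{Q1}.
\end{proof}

\section{The a.c.\ spectrum for square integrable potentials.}

We do not estimate the denominator $\Delta_M$ in terms of $\|V\|$. Instead, we show that it becomes periodic as $M\to\infty$ and that its logarithm then has mean zero. This requires only qualitative information, so in the next two lemmas the constants may depend on the regular potential $V$. We begin with the behavior at the integers, where a channel opens.

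\begin{lemma}\label{threshold}
Let $j\in\Z$, $M\ge|j|$, $\zeta=\sqrt{z-j}$, and $v=\int V_0\,dx$. Then
\begin{equation}\label{local}
\Delta_M(z)=\zeta^{-1}e^{-iv/(2\zeta)}H_M(\zeta),
\end{equation}
where $H_M$ is holomorphic in $|\zeta|<1$. If $j\in\Sigma$, then $\ln|D_M(z)|\le C_M|z-j|^{-1/2}$ for $z\in\Sigma$ close to $j$.
\end{lemma}
\begin{proof}
We have $k_{-j}=\zeta$, and all other $k_n$ extend to nonvanishing holomorphic functions of $\zeta$ in the unit disc. The kernel $R_{-j}$ is the sum of the rank one kernel $i/(2\zeta)$ and a holomorphic term. So $\det(I+RV)$ has at most a simple pole at $\zeta=0$. Since $\tr RV=\sum_{|n|\le M}iv/(2k_n)$, we get \eqref{local}. If $j\in\Sigma$, then $j>0$ and $G_{-j}=R_{-j}$. Hence $D_M$ has a representation of the same form near $\zeta=0$.
\end{proof}

\begin{lemma}\label{mean}
Let $V$ be regular. Let $w\ge0$ be a bounded, compactly supported function such that $\sum_{j\in\Z}w(E+j)$ is constant. Then
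\[
\limsup_{M\to\infty}\int w(E)\ln|\Delta_M(E)|\,dE\le0 .
\]
\end{lemma}
\begin{proof}
In this proof $R$ and $V$ act on $L^2(\T\times[-L,L])$, with all channels present. Then
\[
\Delta_M=\det{}_3(I+\Pi_MRV)\exp\Bigl(-\frac12\sum_{|n|,|m|\le M}c_{nm}\Bigr),
\]
where
\[
c_{nm}=\tr(R_nV_{n-m}R_mV_{m-n})=-\frac1{4k_nk_m}\int e^{i(k_n+k_m)|s|}h_{n-m}(s)\,ds
\]
and $h_l(s)=\int V_l(x-s)V_{-l}(x)dx$. The functions $h_l$ are smooth and compactly supported. They vanish for $|l|>d$, where $d$ is the degree of $V$. As long as $\Im k_n,\Im k_m\ge-1$, a direct estimate and an integration by parts give
\begin{equation}\label{qual}
\|R_n\|_{S_3}\le\|R_n\|_{S_2}\le\frac{C}{|k_n|},\qquad
|c_{nm}|\le\frac{C\chi_{|n-m|\le d}}{|k_n||k_m|(1+|k_n+k_m|)} .
\end{equation}
For $z\in\overline{\C^+}\setminus\Z$, all $k_n$ lie in the first quadrant, so $|k_n+k_m|\ge|k_n|$ and
\begin{equation}\label{sum}
\|R\|_{S_3}^3+\sum_{n,m}|c_{nm}|\le C\sum_n|z+n|^{-3/2}.
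\end{equation}
Therefore $\Delta_M$ converges, locally uniformly on this set, to
\[
\Delta=\det{}_3(I+RV)\exp\Bigl(-\frac12\sum_{n,m}c_{nm}\Bigr).
\]

The function $\Delta$ has no zeros in $\C^+$, because $K$ is self-adjoint. Replacing $z$ by $z+1$ amounts to a shift of the channels, which commutes with $V$. Hence $\Delta(z+1)=\Delta(z)$. By \eqref{sum}, $\Delta\to1$ uniformly in $E$ as $y\to\infty$. The mean of the periodic harmonic function $\ln|\Delta|$ over a period is affine in $y$ and tends to zero. So
\begin{equation}\label{zero}
\int_{-1/2}^{1/2}\ln|\Delta(E+iy)|\,dE=0,\qquad y>0 .
\end{equation}

To pass to the real line, fix $j\in\Z$ and continue the functions $k_n$ in $\zeta=\sqrt{z-j}$. On the circle $|\zeta|=0.9$ we have $\Im k_n\ge-1$ and $|k_n|\ge c\br n^{1/2}$. Also $|k_n+k_m|\ge|k_n|$ there if $|n-m|\le d$ and $|n|$ is large. By \eqref{qual}, the functions $H_M$ from \eqref{local} converge uniformly on this circle, and hence inside it. Thus \eqref{local} holds for $\Delta$ too, with a function $H\not\equiv0$ holomorphic in $|\zeta|<0.9$.

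Take $j=0$, and let $\zeta_1,\dots,\zeta_q$ be the zeros of $H$ in $|\zeta|\le0.8$. We have $2|\zeta-\zeta_l|\ge|z-\zeta_l^2|$. So, for $|E|\le1/2$ and small $y$,
\[
\bigl|\ln|\Delta(E+iy)|\bigr|\le C|E|^{-1/2}+C\sum_l\bigl|\ln|E-\Re\zeta_l^2|\bigr| .
\]
By dominated convergence, \eqref{zero} holds for $y=0$ as well.

Finally, \eqref{local} and the uniform convergence of $H_M$ show that
\[
\ln|\Delta_M(E)|\le C\operatorname{dist}(E,\Z)^{-1/2}
\]
on the support of $w$, uniformly for large $M$. By Fatou's lemma and periodicity,
\[
\limsup_{M\to\infty}\int w\ln|\Delta_M|\,dE\le\int w\ln|\Delta|\,dE
=\int_{-1/2}^{1/2}\ln|\Delta(E)|\sum_jw(E+j)\,dE=0 .\qedhere
\]
\end{proof}

Combining the two determinants, we obtain a Szeg\H{o} condition for any finite number of channels.

\begin{theorem}\label{szego}
Let $A>0$, let $r\ge1$ be an integer, and let $J\subset(0,\infty)$ be a compact interval. There is $\delta_0=\delta_0(A,r,J)>0$ such that the following holds for $0<\delta\le\delta_0$ and for either function $f$ in \eqref{f}. If $V\in L^2(\T\times\R)$ is real and $\|V\|\le A$, then the matrix spectral density $\rho$ of $K$ for the vectors $fe^{-int}$, $0\le n<r$, satisfies
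\[
\int_J\ln\det\rho(E)\,dE\ge-C(A,r,J,\delta).
\]
\end{theorem}
\begin{proof}
Choose $0<E_1<E_2$ with $J\subset(E_1,E_2)$. The constant $C_0$ in Lemma \ref{rough} does not depend on $Y$ or $\delta$, so we can fix $Y\ge\max(1,E_2)$ with $C_0\eta(Y)A\le1/2$. Let $\delta_0$ be the right-hand side of \eqref{delta}. From now on the constants depend only on $A,r,J,\delta$.

Assume first that $V$ is regular, and let $M$ be large. Lemma \ref{rough} gives
\[
\ln|D_M(z)|\le Cy^{-3},\qquad \ln|D_M(E+iY)|\ge-C
\]
in $\Sigma$. By Lemma \ref{threshold}, we may apply Lemma \ref{harmonic} of the appendix to $D_M(z+s)$ for each $s\in[0,1]$. With the weight $w_0$ from that lemma,
\[
\int w_0(E-s)\ln|D_M(E)|\,dE\ge-C .
\]
Integrate in $s$ and put $w(E)=\int_0^1w_0(E-s)\,ds$. This function is continuous, positive on $(E_1,E_2+1)$, and zero elsewhere. Moreover,
\[
\sum_jw(E+j)=\int w_0(s)\,ds,\qquad \int w\ln|D_M|\,dE\ge-C .
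\]
Lemmas \ref{density} and \ref{mean} now imply
\[
\liminf_{M\to\infty}\int w\ln\det\rho_M\,dE\ge-C .
\]
Since $V$ is bounded, $\Pi_MV\Pi_M\to V$ strongly, and so $K_M\to K$ in the strong resolvent sense. By Lemma \ref{semi},
\begin{equation}\label{entropy}
\int w\ln\det\rho\,dE\ge-C .
\end{equation}

A general real $V$ with $\|V\|\le A$ is an $L^2$ limit of regular potentials of norm at most $A$. The spectral measures converge weakly, and a second application of Lemma \ref{semi} gives \eqref{entropy} for $V$.

The positive part of $\ln\det\rho$ is at most $\tr\rho$, and $\int\tr\rho\,dE\le r\|f\|_2^2$. So \eqref{entropy} bounds the weighted integral of the negative part. It remains to note that $w\ge c>0$ on $J$.
\end{proof}

This leads to the solution of the problem.

\begin{theorem}\label{main}
Let $V\in L^2(\T\times\R)$ be real. Then the a.c.\ spectrum of $K$ has infinite multiplicity at almost every point of $\R$. Thus the a.c.\ parts of $K$ and of $U(2\pi,0)$ are unitarily equivalent to $K_0$ and to $e^{2\pi i\partial_x^2}$, respectively. The same holds on the half-line, with the Dirichlet or the Neumann boundary condition.
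\end{theorem}
\begin{proof}
Apply Theorem \ref{szego} with $J=[1,2]$. The matrix $\rho(E)$ has rank $r$ for a.e.\ $E\in J$, so the a.c.\ multiplicity of $K$ is at least $r$ a.e.\ on $J$. Since $r$ is arbitrary, the multiplicity is infinite. Multiplication by $e^{it}$ is a unitary equivalence between $K$ and $K+1$, so this holds a.e.\ on $\R$.

Write $U(2\pi,0)=e^{-2\pi iH}$, where $H$ is self-adjoint and its spectral measure is carried by $[0,1)$. Multiplication by the periodic unitary function $U(t,0)e^{itH}$ transforms $K$ into $-i\partial_t+H=\bigoplus_n(H-n)$. So $H$ is unitarily equivalent to the part of $K$ in $[0,1)$. Therefore the a.c.\ spectrum of $U(2\pi,0)$ has infinite multiplicity a.e.\ on the unit circle, as does that of $e^{2\pi i\partial_x^2}$.

On the half-line, extend $V$ to an even function of $x$. The Dirichlet and the Neumann operators are the restrictions of $K$ to odd and to even functions. Use $f=f^-$ in the first case and $f=f^+$ in the second.
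\end{proof}

{\bf Remark 1.} Let $V(t,|x|)$ be a bounded, time-periodic, radial potential in $\R^3$ with
\[
\int_0^{2\pi}\!\!\int_{\R^3}\frac{V^2}{1+|x|^2}\,dx\,dt<\infty .
\]
On radial functions, the Floquet Hamiltonian reduces to the Dirichlet operator of Theorem \ref{main}. So its a.c.\ spectrum is $\R$, with infinite multiplicity.

\smallskip
{\bf Remark 2.} The theorem also covers the AC Stark Hamiltonian $-\partial_x^2+q(x)+\mathcal E(t)x$, where $q\in L^2(\R)$ is real and the field $\mathcal E$ is continuous and periodic with mean zero. Take periodic $b,c$ with $b'=-\mathcal E$ and $c'=2b$. The Kramers--Henneberger substitution
\[
\psi=\exp\Bigl(ib(t)x-i\int_0^tb^2(s)\,ds\Bigr)u(t,x-c(t))
\]
leads to \eqref{eq} with $V=q(x+c(t))$.

\smallskip
{\bf Remark 3.} The theorem does not exclude embedded singular spectrum, which occurs already for static potentials satisfying \eqref{power}. We make no claim about wave operators.

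\section{Appendix}

Here we prove the two general facts used in Section 2. The first one is a variant of the harmonic measure argument from \cite{K} and \cite{D2}.

\begin{lemma}\label{harmonic}
Let $Y\ge E_2-E_1>0$, $\Sigma_0=\{E_1<E<E_2,\ 0<y<2Y\}$, and $z_0=(E_1+E_2)/2+iY$. There are a constant $C$ and a bounded function $w_0$, positive on $(E_1,E_2)$ and zero elsewhere, with the following property. Let $D$ be holomorphic in $\Sigma_0$ and continuous on $\overline{\Sigma_0}$, except at finitely many real points $p$, near which $\ln|D(z)|\le C_D|z-p|^{-1/2}$. If, for some $B>0$,
\[
\ln|D(z)|\le By^{-3}\ \text{ in }\Sigma_0,\qquad \ln|D(z_0)|\ge-B,
\]
then
\[
\int w_0(E)\ln|D(E)|\,dE\ge-CB .
\]
\end{lemma}
\begin{proof}
Let $\Omega\subset\Sigma_0$ be the union of the open triangle with base $[E_1,E_2]$ and base angles $\pi/4$, and the rectangle $|E-\Re z_0|<(E_2-E_1)/4$, $0<y<2Y$. Let $\omega$ be the harmonic measure of this polygon at $z_0$. On the open base, $\omega$ has a bounded positive density, which we take for $w_0$. Since the angles at $E_1$ and $E_2$ equal $\pi/4$, the part of $\partial\Omega$ within distance $d$ of these vertices has measure $O(d^4)$. Hence
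\[
\int_{\partial\Omega\setminus\R}y^{-3}d\omega<\infty .
\]

The function $u(z)=\sum_p\Re\bigl(-i(z-p)\bigr)^{-3/4}$ is harmonic in $\C^+$ and satisfies $u\ge c\sum_p|z-p|^{-3/4}$. For $\nu>0$, the subharmonic function $\ln|D|-\nu u$ is therefore upper semicontinuous on $\overline\Omega$, with the value $-\infty$ at the points $p$. Since $u\ge0$,
\[
\ln|D(z_0)|-\nu u(z_0)\le\int_{\partial\Omega}\ln|D|\,d\omega\le\int w_0\ln|D|\,dE+CB .
\]
Let $\nu\to0$.
\end{proof}

The second fact is a matrix form of the semicontinuity of the entropy \cite{KS}.

\begin{lemma}\label{semi}
Let $\mu_j$ and $\mu$ be finite nonnegative $r\times r$ matrix measures on $\R$, with a.c.\ densities $\rho_j$ and $\rho$, and let $\mu_j\to\mu$ weakly. Let $w$ be continuous, positive on a bounded open interval $J$, and zero elsewhere. Then
\[
\limsup_{j\to\infty}\int w\ln\det\rho_j\,dE\le\int w\ln\det\rho\,dE .
\]
\end{lemma}
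\begin{proof}
Take a finite partition $\mathcal P$ of $J$ into intervals $J_l$ by points which are not atoms of $\mu$, and put $m_l=\int_{J_l}w\,dE$. The function $\ln\det$ is concave and increasing on nonnegative matrices, so
\[
\int w\ln\det\rho_j\,dE\le\sum_lm_l\ln\det\Bigl(\frac1{m_l}\int_{J_l}w\,d\mu_j\Bigr).
\]
As $j\to\infty$, the right-hand side tends to $\int w\ln\det\rho_{\mathcal P}\,dE$, where $\rho_{\mathcal P}=m_l^{-1}\int_{J_l}w\,d\mu$ on $J_l$.

Now let the mesh of $\mathcal P$ tend to zero. Then $\rho_{\mathcal P}\to\rho$ a.e.\ on $J$, by the differentiation theorem for measures. The integral $\int w\tr\rho_{\mathcal P}\,dE$ does not depend on $\mathcal P$. So the positive parts of $\ln\det\rho_{\mathcal P}$ are bounded in $L^2(w\,dE)$, and their integrals converge. Fatou's lemma, applied to the negative parts, completes the proof.
\end{proof}

\end{document}
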